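\documentclass[12pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\C}{\mathbb{C}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}\newcommand{\p}{\mathfrak{p}}
\newcommand{\A}{\mathcal{A}}\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}\newcommand{\M}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ru}{\mathcal{R}}\newcommand{\Sc}{\mathcal{S}}
\newcommand{\tp}{\otimes}\newcommand{\si}{\sigma}
\newcommand{\al}{\alpha}\newcommand{\bt}{\beta}\newcommand{\la}{\lambda}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\End}{\mathrm{End}}
\newcommand{\Ad}{\mathrm{Ad}}\newcommand{\id}{\mathrm{id}}
\newtheorem{thm}{Theorem}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
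\theoremstyle{definition}
\newtheorem{parag}{}[section]

\begin{document}
\title{Reflection equation and the Kohno--Drinfeld theorem for symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An involution of a simple complex Lie algebra gives rise to two braided module categories over the quantum group. One comes from the cyclotomic Knizhnik--Zamolodchikov equations, the other from the universal K-matrix of a quantum symmetric pair. We prove that they are equivalent for every non-rational complex value of the deformation parameter and, in the Hermitian case, for every non-resonant value of the additional parameter. For positive $q$ the equivalence is unitary, as conjectured by De Commer, Neshveyev, Tuset and Yamashita. Applications to braid groups of type B and to branching rules are given.
\end{abstract}
\tableofcontents

\section{Introduction}

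The aim of this work is to identify the solutions of the reflection equation (RE) that come from quantum groups with those that come from differential equations.

For the Yang--Baxter equation such an identification is classical. By Kohno and Drinfeld \cite{Koh,Dr}, the monodromy of the Knizhnik--Zamolodchikov (KZ) equations is given by the R-matrix of $U_q(\g)$ when $\hbar$ in $q=e^{\pi i\hbar}$ is a formal variable. Kazhdan and Lusztig \cite{KL} proved that the underlying braided categories are equivalent for every complex $\hbar\notin\Q$; see also \cite{NT1}.

Both sides have boundary versions, attached to an involution $\theta$ of $\g$ with eigenspaces $\kk$ and $\p$. Let $t=t^\kk+t^\p$ be the invariant symmetric tensor of $\g$, and let $C^\kk$ be the Casimir element of $\kk$ corresponding to $t^\kk$. The analytic side is the cyclotomic KZ connection \cite{EE,E}, with connection form
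\begin{equation}\label{KZ}
\hbar\sum_i\bigl(2t^\kk_{0i}+C^\kk_i+2xZ_i\bigr)\frac{dz_i}{z_i}
+\hbar\sum_{i<j}\sum_\pm\bigl(t^\kk_{ij}\pm t^\p_{ij}\bigr)\frac{d(z_i\mp z_j)}{z_i\mp z_j}.
\end{equation}
Here $Z$ spans the center of $\kk$ and $x\in\C$. The center is non-zero only for Hermitian pairs. The algebraic side is a coideal subalgebra $B\subset U_q(\g)$, \cite{L,Ko1}, with its universal K-matrix \cite{BW,BK,AV}. The latter obeys
\begin{equation}\label{copr}
\Delta(K)=\Ru_{21}K_2\Ru^\si_{12}K_1,\qquad \Ru^\si:=(\si\tp\id)(\Ru),
\end{equation}
for a diagram automorphism $\si$, and therefore solves the twisted RE. Equation (\ref{copr}) is a form of the equation $\Delta(\Sc)=\Sc_1\Ru'\Sc_2$ by which Mudrov \cite{M} defines universal S-matrices. One passes between the two forms by means of Lusztig's operator for the longest element of the Weyl group, cf.\ \cite{AV}.

Each side is a braided module category over the representations of $U_q(\g)$, \cite{E,Ko2}. De Commer, Neshveyev, Tuset and Yamashita \cite{DNTY1} conjectured that for $0<q<1$ these categories are unitarily equivalent, and confirmed this in rank one. Later they established the equivalence for all symmetric pairs over formal power series in $\hbar$, \cite{DNTY2}. A formal theorem for the cyclotomic equations with $\kk$ replaced by the Cartan subalgebra is due to Brochier \cite{Br}. As far as we know, the conjecture itself has remained open.

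We prove the boundary analog of the Kazhdan--Lusztig theorem. Call $(\hbar,x)\in\C^2$ \emph{non-resonant} if
\begin{equation}\label{nonres}
\hbar\notin\Q,\qquad \hbar x\notin(\Q\setminus\{0\})+\Q\hbar .
\end{equation}
For non-Hermitian pairs we put $x=0$, so that only the first condition remains. Our main result, Theorem \ref{main}, says that \emph{for every symmetric pair and every non-resonant $(\hbar,x)$ the KZ category is equivalent, together with its braiding, to the category of an explicit coideal subalgebra $B_x$}. Every pair with imaginary $\hbar\ne0$ and real $x$ is non-resonant, and then the equivalence is unitary. This proves the conjectured equivalence of the KZ and coideal categories. The conjecture of \cite{DNTY1} also involves a third category, built from Vogan diagrams, which we do not consider.

There are two further consequences. The monodromy of (\ref{KZ}) is given by K- and R-matrices at every non-resonant point, and not only generically. Also, finite dimensional $U_q(\g)$-modules are completely reducible over $B_x$, with the classical branching rules. Here $q$ is any number other than a root of unity; it need not be real or transcendental.

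A formal equivalence is a collection of power series, about whose convergence nothing is known. We do not try to sum them. Instead we use the RE dual $A$ of \cite{M}. A braiding on a module category is a universal S-matrix with coefficients in an algebra of internal endomorphisms, so it defines a homomorphism from $A$ to that algebra. Under suitable conditions the kernel can be recovered from the values of this homomorphism on the invariants of $A$. These values are numbers that depend holomorphically on the parameters, and they are all that has to be continued on the KZ side. It then remains to verify the conditions at each individual point, which we do on the coideal side.

The description of braided module categories through the RE algebra goes back to \cite{DKM,BBJ}. Quantum symmetric spaces were related to the twisted RE algebra by De Commer and Matassa \cite{DM}. Our way of recovering the kernel imitates the uniqueness of the maximal ideal of $U(\g)$ with a given central character. The formal Theorem \ref{formal} is essentially contained in \cite{DNTY2}. We give a short independent proof in the normalization we need.

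The paper is arranged as follows. Section \ref{S2} collects the background. Section \ref{S3} contains a criterion for equivalence of module categories. The two categories are introduced in Section \ref{S4} and compared over power series in Section \ref{S5}. The main theorem is proved in Section \ref{S6}, and Section \ref{S7} contains the applications.

\section{Preliminaries on quantum groups and symmetric pairs}\label{S2}

\begin{parag}{\bf Quantum groups.}
Let $\g$ be a simple complex Lie algebra with simple roots $\al_i$, $i\in I$. Let $G$ be the simply connected group and $T$ its maximal torus. We write $P\supset Q$ for the weight and root lattices, $P^+$ for the dominant weights, and $w_0$ for the longest element of the Weyl group. The invariant form, with short roots of square length $2$, identifies $\h$ with $\h^*$. Put $q^a=e^{\pi i\hbar a}$, $q_i=q^{(\al_i,\al_i)/2}$ and $[y]_i=(q_i^y-q_i^{-y})/(q_i-q_i^{-1})$.

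The algebra $U=U_q(\g)$ has generators $E_i,F_i$ and $L_\bt$, $\bt\in P$. The element $L_\bt$ acts on weight $\nu$ by $q^{(\bt,\nu)}$, and, with $L_i=L_{\al_i}$,
$$\Delta(E_i)=E_i\tp1+L_i\tp E_i,\qquad \Delta(F_i)=F_i\tp L_i^{-1}+1\tp F_i .$$
Let $\Cc$ be the category of finite dimensional $U$-modules with weights in $P$. Its simple objects $V_\la$ have highest and lowest vectors $v_\la^\pm$, and we use the same symbols for the classical modules. The braiding is $c=\mathrm{flip}\circ\Ru$, where
$$\Ru\in\Bigl(1+\sum_{\nu>0}U^+_\nu\tp U^-_{-\nu}\Bigr)q^{-(\mathrm{wt},\mathrm{wt})}.$$
Lusztig's integral form turns each $V_\la$ into an algebraic family in $q$. Near any $\hbar\notin\Q$, and near $\hbar=0$, tensor products decompose regularly in this family.

In the \emph{formal case} $\hbar$ is a variable and the ground ring is $\C[[\hbar]]$. Modules are then free of finite rank, and the operators $\hbar^{-1}\log L_\bt$ are included among the generators.

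Let $\si$ be a diagram automorphism with $\si^2=\id$. Twisting the action by $\si$ gives a strict braided functor $V\mapsto V^\si$. If $\si\la=\la$, we denote by $\si_\la\colon V_\la^\si\to V_\la$ the isomorphism fixing $v_\la^+$.
\end{parag}

\begin{parag}{\bf The Drinfeld category.}
Let $\Dc$ be the category of finite dimensional $\g$-modules with the KZ associator $\Phi(\hbar t_{12},\hbar t_{23})$ and the braiding $\mathrm{flip}\circ q^{-t}$. For $\hbar\notin\Q$ there is a braided equivalence $F\colon\Dc\to\Cc$ with $F(V_\la)\simeq V_\la$, and it can be taken unitary if $\hbar\in i\R$, \cite{KL,NT1}. Any two such equivalences are monoidally isomorphic \cite{NT2}. The same holds in the formal case, with all data trivial modulo $\hbar$, \cite{Dr}. In particular, there is a monoidal isomorphism $\eta\colon F(V^\si)\to F(V)^\si$.

\begin{lemma}\label{pin}
One can choose $\eta$ so that $\si_\la\circ\eta=F(\si_\la)$ whenever $\si\la=\la$.
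\end{lemma}
\begin{proof}
We may assume $\si\neq\id$. Write $\si_\la\circ\eta=\epsilon(\la)F(\si_\la)$ with a scalar $\epsilon(\la)$. For $\si$-fixed $\la,\la',\nu$, the maps $\si_\la\tp\si_{\la'}$ and $\si_\nu$ define an involution $\si$ of $\Hom(V_\nu,V_\la\tp V_{\la'})$ in each of the two categories. The functor $F$ intertwines these involutions up to the factor $\epsilon(\la)\epsilon(\la')/\epsilon(\nu)$. For $\nu=\la+\la'$ both are trivial, so $\epsilon$ is a character of $P^\si$.

The lattice $Q^\si$ is spanned by the sums $\bt$ over $\si$-orbits of simple roots. Take $\la=\la'$ large and $\nu=2\la-\bt$. On the multiplicity space the braiding equals $q^a\bar c$, where $\bar c$ is an involution commuting with $\si$ and $a$ is the same in both categories. The trace of $\si\bar c$ is an integer, hence independent of $q$. So in both categories it equals the classical trace of $\si\circ\mathrm{flip}$.

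To compute it, subtract the contribution of $V_{2\la}$ from the trace on the weight space $(V_\la\tp V_\la)_\nu$; the other higher components are interchanged by $\si$. The result is $0-1$ if $\bt$ is simple, $2-1$ if $\bt$ is a sum of two orthogonal roots, and $2-0$ otherwise. It is never zero, whence $\epsilon(\bt)=1$.

Thus $\epsilon$ extends to a character of $P/Q$, that is, to a monoidal automorphism of the identity functor. Divide $\eta$ by it. In the formal case $\epsilon$ is already trivial, because it has finite order and is $1$ modulo $\hbar$.
\end{proof}
From now on we identify $\Dc$ with $\Cc$ by means of $F$ and this $\eta$.
\end{parag}

\begin{parag}{\bf Symmetric pairs.}\label{sym}
Up to conjugation, an involution $\theta\ne\id$ of $\g$ is described by a Satake diagram $(X,\tau)$, $X\subsetneq I$, see \cite{Ko1}. It fixes the subalgebra $\g_X$ pointwise and acts on $\h$ as $-w_X\tau$, where $w_X$ is the longest element for $X$. The set $X$ is stable under $\tau$ and $-w_0$. Put
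$$\si=-w_0\tau,\qquad I_0=\{i\in I\mid\theta\al_i=-\al_i\},\qquad \Lambda=(1-\theta)P,\qquad \Lambda^+=\Lambda\cap P^+.$$

The group $G^\theta$ is connected \cite{St}. In the Hermitian case $\si=\id$, and the center of $\kk$ is spanned by an element $Z$ acting on $\p$ with eigenvalues $\pm1$. Otherwise we put $Z=0$. On an irreducible $G^\theta$-module $\nu$ the elements $C^\kk$ and $Z$ act by rational numbers $C(\nu)$ and $Z(\nu)$. One has $C(\nu)>0$ unless $\nu$ is trivial.

Let $h\in\h$ satisfy $\al_i(h)=0$ for $i\in X$ and $\al_i(h)=1$ otherwise. Then $\theta h=w_0h=-h$ and $\si h=h$. The eigenvalues of $h$ define a grading $V=\oplus_kV(k)$ of classical and quantum modules. The extreme components $V_\la^{\rm top}$ and $V_\la^{\rm bot}$ have opposite degrees and are irreducible over $\g_X$, respectively over its quantum analog $U_X\subset U$.

We use two classical facts. The first is the Cartan--Helgason theorem \cite[Ch.~V, \S4]{He}.

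\smallskip\noindent(S1) \emph{The lattice $\Lambda$ consists of those $\mu\in P$ for which $\theta\mu=-\mu$ and $\langle\mu,\al_i^\vee\rangle$ is even for all $i\in I_0$. The space of $G^\theta$-invariants in $V_\mu$ is a line if $\mu\in\Lambda^+$, and is zero otherwise.}

\smallskip
A $G^\theta$-module $N$ is graded by $P/\Lambda$, the character group of $T^\theta$. Let $N[\la]$ be the space of vectors of degree $\la+\Lambda$ that are highest for $\g_X$.

\smallskip\noindent(S2) \emph{Given $N$, every class in $P/\Lambda$ that is dominant for $\g_X$ contains $\la\in P^+$ such that evaluation at $v_\la^+$ is a bijection $\Hom_{G^\theta}(V_\la,N)\to N[\la]$.}

\smallskip
For this see \cite{Kos}. Geometrically, a section of a homogeneous bundle over the open affine $G^\theta$-orbit in the flag variety of type $X$ extends to the whole variety after a sufficiently ample twist.
\end{parag}

\section{Reflection equation dual and module categories}\label{S3}

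\begin{parag}{\bf Braided module categories.}
We consider linear idempotent complete right $\Cc$-module categories $\M$ and omit associators from formulas. A \emph{$\si$-braiding} on $\M$ is a natural isomorphism $e_{n,V}\colon n\tp V\to n\tp V^\si$, $n\in\M$, $V\in\Cc$, such that
\begin{align}
e_{n\tp V,W}&=c_{W^\si,V}\,(e_{n,W}\tp1)\,c_{V,W},\label{oct}\\
e_{n,V\tp W}&=e_{n\tp V^\si,W}\,(e_{n,V}\tp1).\label{rib}
\end{align}

Our categories have a \emph{base object} $m$. This means that $\End(m)$ is the ground ring and that every object is a summand of some $m\tp V$. The spaces of morphisms have finite rank. By (\ref{oct}), a braiding is determined by the family $e_V=e_{m,V}$, which satisfies
\begin{equation}\label{fus}
e_\C=1,\qquad e_{V\tp W}=c_{W^\si,V^\si}\,(e_W\tp1)\,c_{V^\si,W}\,(e_V\tp1).
\end{equation}
Any family $e_V\colon m\tp V\to m\tp V^\si$ that is natural in $V$ and obeys (\ref{fus}) will be called an \emph{S-matrix} of $(\M,m)$. For operators on $V$ itself, (\ref{fus}) is the identity (\ref{copr}).
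\end{parag}

\begin{parag}{\bf The moment map.}
The space $\A_m=\oplus_\la\Hom(m\tp V_\la,m)\tp V_\la$ is a $U$-module algebra, whose product is induced by composition. Duality in $\Cc$ gives
$$\Hom(m\tp V,m\tp W)=\Hom_U(V,\A_m\tp W).$$
Hence $\M$ is the category of direct summands of the free equivariant $\A_m$-modules $\A_m\tp V$.

The \emph{RE dual} is the $U$-module $A=\oplus_\la V_\la\tp(V_\la^\si)^*$. It comes with canonical maps $j_V\colon V\tp(V^\si)^*\to A$ for all $V\in\Cc$. Natural families $e_V\colon V\to\A_m\tp V^\si$ are in bijection with $U$-linear maps $\phi\colon A\to\A_m$. After passing to duals, (\ref{fus}) takes the form
$$\mathrm{mult}\circ(\phi j_V\tp\phi j_W)=\phi\circ j_{V\tp W}\circ b_{V,W},$$
where $b_{V,W}$ is an isomorphism composed of braidings of $\Cc$. The product on $A$ is defined by this formula with $\phi=\id$. Thus every S-matrix gives a homomorphism $\phi\colon A\to\A_m$, called the \emph{moment map}, cf.\ \cite{M,DKM,BBJ}. In the formal case $A/\hbar A=\C[G]$, with $G$ acting by $\si$-twisted conjugation.

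If $\phi$ is onto, then all morphisms $m\tp V\to m\tp W$ are sums of composites of the $e_{V'}\tp1$ and morphisms of $\Cc$. If two moment maps are onto and have the same kernel, then the two algebras $\A_m$ are isomorphic. We then obtain an equivalence of module categories that preserves the base objects and the S-matrices.
\end{parag}

\begin{parag}{\bf The central character.}
Let $\mathsf E$ denote the projection of a $U$-module algebra onto its invariants. The restriction $\chi$ of $\phi$ to $A^U$ takes scalar values, and we call it the \emph{central character}. The space $A^U$ has a basis $a_\la$ labeled by the dominant weights with $\si\la=\la$. Explicitly,
\begin{equation}\label{loop}
\chi(a_\la)=\mathrm{pr}\circ(\si_\la e_{V_\la}\tp1)\circ\mathrm{in},
\end{equation}
where $\mathrm{in}\colon\C\to V_\la\tp V_\la^*$ and $\mathrm{pr}\colon V_\la\tp V_\la^*\to\C$ are any morphisms of $\Cc$ with $\mathrm{pr}\circ\mathrm{in}=1$.

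By duality, the bilinear form $\mathsf E(ab)$ on $\A_m$ is non-degenerate exactly when the composition pairings
\begin{equation}\label{pair}
\Hom(m\tp V_\mu,m)\times\Hom(m,m\tp V_\mu)\to\End(m),\qquad\mu\in P^+,
\end{equation}
are non-degenerate.

\begin{propn}\label{crit}
Let $\hbar\notin\Q$. Let $(\M,m)$ and $(\M',m')$ carry S-matrices with the same central character $\chi$. Suppose that
\begin{itemize}
\item[(a)] the moment map $\phi'$ of $\M'$ is onto;
\item[(b)] the pairings (\ref{pair}) for $\M'$ are non-degenerate;
\item[(c)] $\dim\Hom(m\tp V_\mu,m)\le\dim\Hom(m'\tp V_\mu,m')$ for all $\mu$.
\end{itemize}
Then $\phi$ is onto and $\ker\phi=\ker\phi'$.
\end{propn}
\begin{proof}
Put $J=\{a\in A\mid\chi(\mathsf E(ab))=0\text{ for all }b\in A\}$. Equivariance gives $\chi(\mathsf E(ab))=\mathsf E(\phi(a)\phi(b))$, and likewise for $\phi'$. Hence $\ker\phi\subset J$, while (a) and (b) imply $\ker\phi'=J$. So $\A_{m'}$ is a quotient of the submodule $\phi(A)\subset\A_m$. By (c), the finite multiplicities of the $V_\mu$ in these three modules coincide.
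\end{proof}
\end{parag}

\section{Two module categories of a symmetric pair}\label{S4}

\begin{parag}{\bf Coideal subalgebras.}\label{coid}
Let $T_X$ be Lusztig's automorphism for $w_X$. The standard coideal subalgebra $B$ is generated by $U_X$, the $L_\bt$ with $\bt\in P^\theta$, and
$$B_i=F_i+c_iT_X(E_{\tau i})L_i^{-1},\qquad i\notin X.$$
We take the standard parameters, see \cite{BK,DM}. Each $c_i$ is a root of unity times a rational power of $q$, and $c_{\tau i}=\pm c_i$. At $\hbar=0$ the generators of $B$ become generators of $\kk$, \cite{L,Ko1}.

For $i\in I_0$ one has $B_i=F_i+c_iE_iL_i^{-1}$. Choose $\kappa_i$ with $\kappa_i^2=q_ic_i$, and let $b_i\in\kk$ be the limit of $B_i/\kappa_i$ at $\hbar=0$. It is conjugate to the coroot $\al_i^\vee$.

Define $B_x$ by replacing the generators $B_i$ with
\begin{equation}\label{Bx}
B_i^x=F_i+c_iq^{-2x(Z,\al_i)}T_X(E_{\tau i})L_i^{-1}+s_i(x)L_i^{-1},
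\end{equation}
where $s_i(x)=\kappa_i[x(Z,b_i)]_i$ for $i\in I_0$ and $s_i(x)=0$ otherwise. The numbers $(Z,\al_i)$ and $(Z,b_i)$ are rational. The $B_x$ are right coideal subalgebras of Letzter--Kolb type, and $B_0=B$.

Let $\Nc_x$ be the category of direct summands of the $B_x$-modules $V\in\Cc$, with all $B_x$-linear maps as morphisms. It is a right $\Cc$-module category whose base object is the trivial module $\C$.

\begin{lemma}\label{cyc}
Each of the vectors $v_\la^\pm$ generates $V_\la$ over $B_x$. This holds for $\hbar\notin\Q$ and in the formal case.
\end{lemma}
\begin{proof}
The component of $B_i^x$ of lowest degree with respect to $h$ is $F_i$. These elements and $U_X$ generate an algebra containing $U^-$. Induction on the degree settles the case of $v_\la^+$. The component of highest degree is a non-zero multiple of $T_X(E_{\tau i})L_i^{-1}$. The elements $T_X(E_i)$, $i\notin X$, and $U_X$ generate an algebra containing $U^+$, which settles the case of $v_\la^-$. In the formal case, argue modulo $\hbar$ and apply Nakayama's lemma.
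\end{proof}

We also need the spectrum of $B_i^x$ for $i\in I_0$, cf.\ \cite{Koo}. Put $y=x(Z,b_i)$. On the two-dimensional module of the $i$-th copy of $U_q(\mathfrak{sl}_2)$ the eigenvalues are $\kappa_i[y\pm1]_i$. Iterating with the help of $\Delta(B_i^x)=B_i^x\tp L_i^{-1}+1\tp B_i$, we find that on its $n$-th tensor power the eigenvalues have the form
\begin{equation}\label{spec}
\kappa_i[y+k]_i,\qquad k\in\Z,\quad k\equiv n \bmod 2.
\end{equation}
\end{parag}

\begin{parag}{\bf The K-matrix.}
We use the following result of \cite{BK}, see also \cite{Ko2,AV}. Over $\C(q^{1/d})$, for a suitable $d$, there is a natural family of $B$-linear isomorphisms $K_V\colon V\to V^\si$ obeying (\ref{fus}). It has the form
$$K=\mathfrak X\,\xi\,T_{w_X}^{-1}T_{w_0}^{-1}.$$
Here $\mathfrak X\in1+\prod_{\nu>0}U^+_\nu$, the $T_w$ are Lusztig's operators, and $\xi$ acts on each weight space by a root of unity times a rational power of $q$. In particular,
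\begin{equation}\label{tri}
K\,V(k)\subset\bigoplus_{l\ge-k}V^\si(l).
\end{equation}

A $B_x$-linear map $V_\la\to V_\la^\si$ satisfying (\ref{tri}) restricts to a $U_X$-linear map $V_\la^{\rm bot}\to(V_\la^\si)^{\rm top}$. By Schur's lemma and Lemma \ref{cyc},
\begin{equation}\label{uniq}
\text{\emph{such a map is unique up to a scalar.}}
\end{equation}
The vector $Kv_\la^-$ is the $U_X$-lowest vector of $(V_\la^\si)^{\rm top}$, of weight $\theta w_0\la$. By the explicit formula, it is regular and non-zero for $\hbar\notin\Q$ and for $\hbar=0$. By Lemma \ref{cyc}, $K$ itself is regular at all these points.

\begin{lemma}\label{limit}
At $\hbar=0$ the K-matrix becomes an element $g\in G$ with $\theta=\Ad(g^{-1})\circ\si$.
\end{lemma}
\begin{proof}
At $\hbar=0$ the family $K_V$ is natural and multiplicative by (\ref{fus}). So it is given by some $g\in G$. The automorphism $\psi=\theta\circ\Ad(g^{-1})\circ\si$ fixes $\kk$ pointwise. Hence it preserves $\p=\kk^\perp$ and commutes with $\theta$. By (\ref{tri}) it preserves the parabolic subalgebra $\g(\ge0)$, and therefore also $\g(\le0)=\theta\g(\ge0)$.

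Since $\kk$ maps onto $\g/\g(\ge0)$ and $\g/\g(\le0)$, the action of $\psi$ on these quotients is trivial. So it is trivial on their duals $\g(>0)$ and $\g(<0)$, which generate $\g$.
\end{proof}
\end{parag}

\begin{parag}{\bf The KZ category.}\label{KZcat}
Let $n$ be a finite dimensional $G^\theta$-module and $V,W\in\Dc$. Number the factors of $n\tp V\tp W$ by $0,1,2$. Put $D=2t^\kk_{01}+C^\kk_1+2xZ_1$ and consider the equation
$$Y'(w)=\hbar\Bigl(\frac{D}{w}+\frac{t^\kk_{12}+t^\p_{12}}{w-1}+\frac{t^\kk_{12}-t^\p_{12}}{w+1}\Bigr)Y(w),\qquad 0<w<1.$$
Under (\ref{nonres}), no two eigenvalues of the residue at $0$, or of the residue at $1$, differ by a non-zero integer. So there are unique solutions $Y_0\sim w^{\hbar D}$ and $Y_1\sim(1-w)^{\hbar t_{12}}$. Set $\Psi=Y_1^{-1}Y_0$.

For fixed modules, $\Psi$ is holomorphic in $\hbar$ and $s=\hbar x$ outside a locally finite union of resonant lines. None of these lines passes through $(0,0)$. Moreover, $\Psi=1$ when $\hbar=0$ and $s$ is small.

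The associator $\Psi$ makes the $G^\theta$-modules a module category $\M_x$ over $\Dc$, and $q^{-D}\colon n\tp V\to n\tp V^\theta$ is a $\theta$-twisted braiding on it. These identities are proved in \cite{EE,E,DNTY1}, and they extend to all non-resonant parameters by holomorphy. They also make sense in the formal case, for any $x\in\C[[\hbar]]$.

The element $g$ of Lemma \ref{limit} is a monoidal isomorphism $V^\theta\to V^\si$. Hence
\begin{equation}\label{eKZ}
e_{n,V}=(1\tp g)\,q^{-D}
\end{equation}
is a $\si$-braiding on $\M_x$. The base object is the trivial module. The braid group representations defined by $\Psi$, $\Phi$ and the two braidings are the monodromy representations of (\ref{KZ}), \cite{E}.
\end{parag}

\section{Formal deformation parameter}\label{S5}

Throughout this section the ground ring is $\C[[\hbar]]$.

\begin{parag}{\bf Rigidity of a symmetric conjugacy class.}
\begin{thm}\label{formal}
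The moment maps of $\M_0$ and $\Nc_0$ are onto and have the same kernel. The resulting equivalence is the identity modulo $\hbar$.
\end{thm}
\begin{proof}
Let $\phi_x\colon A\to\A_x$, $x\in\C[[\hbar]]$, and $\phi'\colon A\to\Oc$ be the moment maps of $\M_x$ and $\Nc_0$. We have $\A_x/\hbar\A_x=\C[G^\theta\backslash G]$. The algebra $\Oc/\hbar\Oc$ embeds in the same ring, because a $B$-invariant functional reduces to a $\kk$-invariant one.

All the S-matrices reduce to $g$. Hence modulo $\hbar$ all the moment maps are the pull-back along
$$G^\theta\backslash G\to G,\qquad a\mapsto\si(a)^{-1}ga.$$
This map is a closed embedding \cite{Ri}. Denote its image by $\Sigma$ and the ideal of $\Sigma$ by $J_0$. Nakayama's lemma, applied to each isotypic component, shows that $\phi_x$ and $\phi'$ are onto and that $\Oc/\hbar\Oc=\C[\Sigma]$. Their kernels reduce to $J_0$.

Suppose that $\phi'(\ker\phi_x)\subset\hbar^k\Oc$, which is true for $k=1$. Then $\hbar^{-k}\phi'$ induces a $G$-equivariant $\C[G]$-linear map $J_0\to\C[\Sigma]$. This is an invariant section $\delta$ of the normal bundle of $\Sigma$. The normal space at $g$ is $\g/(1-\theta)\g=\kk$, so $\delta\in\kk^{G^\theta}=\C Z$. If $\delta=0$, the inclusion holds with $k+1$ in place of $k$. In the non-Hermitian case we conclude that $\ker\phi_0\subset\ker\phi'$.

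In the Hermitian case, replace $x$ by $x+a\hbar^{k-1}$ with $a\in\C$. This changes $\Psi$ only in order $\hbar^{k+1}$, and it multiplies the S-matrix by $1-2\pi ia\hbar^kZ$ modulo $\hbar^{k+1}$. So $\delta$ changes by a fixed non-zero multiple of $aZ$, and we can choose $a$ to make it vanish. In the limit we obtain $x_0\in\C[[\hbar]]$ with $\ker\phi_{x_0}\subset\ker\phi'$.

In both cases the inclusion of kernels is an equality, since the isotypic components of the two quotients are free of the same rank. The isomorphism of the quotients is the identity modulo $\hbar$.

It remains to show that $x_0=0$ in the Hermitian case. We first find a Hopf automorphism $\gamma$ of $U$ that preserves $B$ and the grading by $h$, and whose classical limit sends $Z$ to $-Z$. The character $(Z,\cdot)$ of $\kk$ vanishes on $\g_X$. It also vanishes on the limits of the $B_i$ with $i\notin I_0$, since these have non-zero $\h^\theta$-weights. So there are two cases.
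\begin{itemize}
\item $(Z,b_i)\ne0$ for some $i\in I_0$. Take $\gamma=\Ad(u)$, where $u\in T$ satisfies $\al_i(u)=-1$ and $\al_j(u)=1$ for $j\ne i$.
\item $(Z,\al_i-\al_{\tau i})\neq0$ for some $i\notin X$. Take $\gamma=\Ad(u)\circ\tau$, with $u\in T$ chosen to compensate the signs in $c_{\tau j}=\pm c_j$.
\end{itemize}

Let $V$ be the quantum adjoint module. Recall that $\si=\id$. Both $K_V$ and $K_{V^\gamma}$ are $B$-linear endomorphisms of $V$ obeying (\ref{tri}), so they are proportional by (\ref{uniq}). Consider the $B$-isotypic summand of $V$ that deforms the $\nu$-isotypic component of $\g$. By (\ref{eKZ}), these two operators act on it by
$$q^{-C(\nu)-2x_0Z(\nu)}\quad\text{and}\quad q^{-C(\nu)+2x_0Z(\nu)},$$
up to roots of unity. Comparing the two components with $Z(\nu)=\pm1$, we see that $q^{8x_0}$ is a root of unity. Hence $x_0=0$.
\end{proof}
\end{parag}

\begin{parag}{\bf Shift by characters.}
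Let $\Gamma$ be the set of $n\in\Q$ for which the character $n(Z,\cdot)$ of $\kk$ integrates to $G^\theta$. In the Hermitian case it is an infinite cyclic group. In the other case we put $\Gamma=\{0\}$.

\begin{propn}\label{shift}
For $n\in\Gamma$, the category $\Nc_n$ has an S-matrix $K^n$ obeying (\ref{tri}) and
\begin{equation}\label{norm}
K^nv_\la^-=q^{-2n(Z,w_0\la)}Kv_\la^- .
\end{equation}
There is an equivalence $\M_n\simeq\Nc_n$ preserving the base objects and the S-matrices.
\end{propn}
\begin{proof}
Let $\C_n\in\M_0$ be the one-dimensional module with character $n(Z,\cdot)$. Tensoring with it adds $2nZ_1$ to $D$. So $\M_0$ with the base object $\C_n$ is $\M_n$. By Theorem \ref{formal}, $\C_n$ corresponds to a rank one $B$-summand $M_n$ of some $V'\in\Cc$.

We compute the character $\zeta$ of $B$ on $M_n$. It is the counit on $U_X$. It kills $B_i$ for $i\notin I_0$, because $B_i$ then has a non-zero weight under the $L_\bt$, $\bt\in P^\theta$. The values $\zeta(L_\bt)$, and $\zeta(B_i)$ for $i\in I_0$, are eigenvalues of these elements on $V'$. So they have the form $q^a$ with $a\in\Q$ and, by (\ref{spec}), $\kappa_i[k]_i$ with $k\in\Z$. The classical limit determines $a$ and $k$, and gives
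$$\zeta(L_\bt)=q^{n(Z,\bt)},\qquad \zeta(B_i)=s_i(n).$$

The coproduct of $T_X(E_{\tau i})$ is $T_X(E_{\tau i})\tp1+L_{-\theta\al_i}\tp T_X(E_{\tau i})$ plus terms whose first factor contains some $E_j$, $j\in X$, see \cite[\S7]{Ko1}. It follows that $(\zeta\tp\id)\Delta(B_i)=B_i^n$. Thus $\Nc_0$ with the base object $M_n$ is $\Nc_n$, and the equivalence follows.

By (\ref{oct}), the S-matrix $K^n$ is the restriction of $\Ru^\si_{21}K_2\Ru_{12}$ to $M_n\tp V$. In the second tensor factor, $\Ru_{12}$ does not raise the degree and $\Ru^\si_{21}$ does not lower it. This gives (\ref{tri}). On $M_n\tp v_\la^-$ only the Cartan parts of the two R-matrices contribute, because $Kv_\la^-$ has the top degree and $M_n$ is $U_X$-invariant. Together they act on $M_n$ by $L_{-(1+\theta)w_0\la}$. This is (\ref{norm}).
\end{proof}
\end{parag}

\section{Numerical deformation parameter}\label{S6}

\begin{parag}{\bf The K-matrix of $B_x$.}
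Let $d$ be a common denominator of all the exponents involved. Call a function \emph{rational} if it is rational in $q^{1/d}$ and $q^{x/d}$; in the non-Hermitian case the second variable is absent. The \emph{formal points} are those where $\hbar$ is a formal variable and $x\in\Gamma$. A rational function that vanishes at all but finitely many formal points of the Hermitian case, or at the single formal point of the other case, is zero. We refer to this as \emph{density}.

Fix $(\hbar,x)$ with $\hbar\notin\Q$. By Lemma \ref{cyc}, there are words $u_k$ in the generators of $B_x$ such that the vectors $u_kv_\la^-$ form a basis of $V_\la$ at this point. Define
$$K^x(u_kv_\la^-)=q^{-2x(Z,w_0\la)}\,\si(u_k)Kv_\la^-,$$
where the action on the right is that of $V_\la$. This operator is rational, and it is regular at the chosen point. By (\ref{norm}) it equals $K^n$ at every formal point where the $u_kv_\la^-$ are independent.

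By density, $K^x$ does not depend on the choice of the words, is $B_x$-linear, and obeys (\ref{fus}) and (\ref{tri}). Thus $K^x$ is an S-matrix of $\Nc_x$ for all $\hbar\notin\Q$ and all $x$. Let
$$\phi'\colon A\to\Oc=\bigoplus_\mu\Hom_{B_x}(V_\mu,\C)\tp V_\mu$$
be its moment map.

For the rest of the paper $(\hbar,x)$ is non-resonant. We verify the hypotheses of Proposition \ref{crit} at this point.
\end{parag}

\begin{parag}{\bf Spherical vectors.}
\begin{lemma}\label{grad}
For $V\in\Cc$, the projections defined by the grading of $V$ by $P/\Lambda$ belong to the image of $B_x$ in $\End(V)$. Consequently, submodules and morphisms of $B_x$-modules $V\in\Cc$ respect this grading.
\end{lemma}
\begin{proof}
The elements $L_\bt$, $\bt\in P^\theta$, separate the weights modulo $\ker(1+\theta)$. By (S1), it remains to detect the parity of $\langle\nu,\al_i^\vee\rangle$ for $i\in I_0$.

The subspaces of even and odd weights are $B_i^x$-stable, and the spectra of $B_i^x$ on them have the form (\ref{spec}). An equality $[y+k]_i=[y+k']_i$ with $k\neq k'$ forces $q_i^{2y+k+k'}=-1$, which contradicts (\ref{nonres}). So the two spectra are disjoint, and the projections are polynomials in $B_i^x$. For the statement about morphisms, apply this to the direct sum of the source and the target.
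\end{proof}

\begin{propn}\label{sph}
The space $\Hom_{B_x}(V_\mu,\C)$ is a line for $\mu\in\Lambda^+$ and is zero otherwise. The pairings (\ref{pair}) for $\Nc_x$ are non-degenerate.
\end{propn}
\begin{proof}
By Lemma \ref{cyc}, an invariant functional is determined by its value on $v_\mu^+$. By Lemma \ref{grad}, this value is zero unless $\mu\in\Lambda$.

Let $\mu\in\Lambda^+$. At the formal points an invariant functional exists, by Proposition \ref{shift} and (S1). Arguing as for $K^x$, we obtain a rational invariant functional $f$ with $f(v_\mu^+)=1$, regular for all $\hbar\notin\Q$. Applying the same construction to the dual module, we obtain an invariant vector $v\in V_\mu$ that is rational, regular and nowhere zero. It spans $\Hom_{B_x}(\C,V_\mu)$. We must show that $f(v)\ne0$.

Consider the operator $\Theta=K^x_{V_\mu^\si}K^x_{V_\mu}$ on $V_\mu$. Since $\theta^2=\id$, the element $\si(g)g$ is central, and it acts on $V_\mu$ by a root of unity $z$. By Proposition \ref{shift} and (\ref{eKZ}), at the formal points we have $f\Theta=zf$, $\Theta v=zv$, and
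$$\det(\mathsf T-\Theta)=\prod_\nu\bigl(\mathsf T-zq^{-2(C(\nu)+2xZ(\nu))}\bigr)^{\dim\nu}.$$
The product is over the irreducible $G^\theta$-constituents $\nu$ of $V_\mu$, counted with multiplicities. By density these identities hold everywhere.

If $z$ is a simple root of the characteristic polynomial, then $f(v)\ne0$. The trivial constituent occurs once. Therefore the zeros of $f(v)$ lie on the curves
$$\hbar\bigl(C(\nu)+2xZ(\nu)\bigr)=k,\qquad k\in\Z,\quad \nu\text{ non-trivial}.$$
The curves with $k\ne0$ consist of resonant points. The curves with $k=0$ require $Z(\nu)\neq0$, since $C(\nu)>0$. This settles the non-Hermitian case.

In the Hermitian case the remaining curves are lines $x=r$ with $r\in\Q$. Suppose that $f(v)$ vanishes at a non-resonant point of such a line. Near this point the zero set is contained in the line. A holomorphic function of two variables has no isolated zeros, so $f(v)$ vanishes identically on the line.

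On the other hand, Lemma \ref{cyc} shows that on this line $f$ and $v$ are regular at $\hbar=0$. There they become a non-zero $G^\theta$-invariant functional and a non-zero $G^\theta$-invariant vector. Their pairing is not zero, as $G^\theta$ is reductive. This is a contradiction.
\end{proof}
\end{parag}

\begin{parag}{\bf Surjectivity of the moment map.}
The set $\Lambda^+$ is stable under $\mu\mapsto\mu^*=-w_0\mu$. By Proposition \ref{sph}, $\Oc=\oplus_{\mu\in\Lambda^+}\Oc_\mu$, where $\Oc_\mu$ is simple with lowest weight $-\mu$, and
\begin{equation}\label{unit}
1\in\Oc_\mu\Oc_{\mu^*}.
\end{equation}

\begin{propn}\label{onto}
The moment map $\phi'$ is onto.
\end{propn}
\begin{proof}
We first show that
\begin{equation}\label{top}
\Oc_\mu\subset\phi'(A)\quad\text{for all }\mu\in(1-\theta)P^+ .
\end{equation}
Regard $K^x_{V_\la}$ as a $B_x$-invariant functional on $V_\la\tp(V_\la^\si)^*$. The component of lowest degree of this module is $V_\la^{\rm bot}\tp((V_\la^\si)^{\rm top})^*$. On it the functional is $U_X$-invariant and non-zero. So it does not vanish on a $U_X$-invariant vector of this component, whose weight is $(1-\theta)w_0\la$.

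This vector is killed by $F_i$ for $i\in X$ by invariance, and for $i\notin X$ by degree. Hence it generates a simple module of lowest weight $(1-\theta)w_0\la$, on which $\phi'$ is not zero. As $-w_0\la$ runs over $P^+$, this proves (\ref{top}).

Now let $\mu\in\Lambda^+$ be arbitrary. Let $\rho$ be the half-sum of the positive roots, and put $\nu=2N(1-\theta)\rho$ with $N$ large. Every constituent of $\Oc_\mu\Oc_\nu$ has the form $\Oc_{\nu+\bt}$, where $\bt\in\Lambda$ is a weight of $V_\mu$. Write each of these finitely many weights as $\bt=(1-\theta)\bt'$ with $\bt'\in P$. Then
$$\nu+\bt=(1-\theta)(2N\rho+\bt')\in(1-\theta)P^+,$$
so $\Oc_\mu\Oc_\nu\subset\phi'(A)$ by (\ref{top}).

Next, $\nu^*/2\in\Lambda^+$ and $\nu^*=(1-\theta)(\nu^*/2)$, so $\Oc_{\nu^*}\subset\phi'(A)$ as well. By (\ref{unit}),
$$\Oc_\mu\subset\Oc_\mu\Oc_\nu\Oc_{\nu^*}\subset\phi'(A).\qedhere$$
\end{proof}
\end{parag}

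\begin{parag}{\bf The equivalence.}
\begin{thm}\label{main}
Let $\theta$ be an involution of a simple complex Lie algebra, and let $(\hbar,x)$ be non-resonant. Then $K^x$ defines a $\si$-braiding on $\Nc_x$. There is an equivalence $\M_x\simeq\Nc_x$ of $\si$-braided module categories over $\Dc\simeq\Cc$ that sends the trivial module to the trivial module.
\end{thm}
\begin{proof}
We compare the central characters $\chi$ of $\M_x$ and $\chi'$ of $\Nc_x$. Fix $\la$ with $\si\la=\la$.

By Lemma \ref{pin}, the number $\chi(a_\la)$ can be computed from (\ref{loop}) inside $\Dc$. It is an expression in $\Psi^{\pm1}$, the operator (\ref{eKZ}), and the classical maps $\si_\la$, $\mathrm{in}$, $\mathrm{pr}$. In particular, it does not involve $F$. So it is a holomorphic function of $(\hbar,s)$, $s=\hbar x$, on the complement of a locally finite union of lines. This complement is connected and contains $(0,0)$. Substituting $s=n\hbar$ in the Taylor series gives the central character of the formal category $\M_n$.

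The number $\chi'(a_\la)$ is a rational function of $e^{\pi i\hbar/d}$ and $e^{\pi is/d}$, regular for $\hbar\notin\Q$. Multiply $\chi(a_\la)-\chi'(a_\la)$ by the denominator of $\chi'(a_\la)$. By Proposition \ref{shift}, the resulting holomorphic function vanishes near the origin on the lines $s=n\hbar$, $n\in\Gamma$. In the Hermitian case there are infinitely many such lines, and in the other case $\hbar$ is the only variable. Hence the function is identically zero, and $\chi=\chi'$ at all non-resonant points.

Now apply Proposition \ref{crit} with $\M=\M_x$ and $\M'=\Nc_x$. Condition (a) is Proposition \ref{onto}. Conditions (b) and (c) follow from Proposition \ref{sph} and (S1). We obtain an equivalence of module categories that preserves the S-matrices. By (\ref{oct}), it carries the braiding of $\M_x$ to the operators $\Ru^\si_{21}K^x_2\Ru_{12}$, which therefore form a braiding on $\Nc_x$.
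\end{proof}
\end{parag}

\section{Applications}\label{S7}

\begin{parag}{\bf Complete reducibility.}
Theorem \ref{main} shows that $\Nc_x$ is a semisimple category. We now check that its simple objects are simple as $B_x$-modules. Denote by $n_q\in\Nc_x$ the image of a $G^\theta$-module $n$.

\begin{corollary}\label{red}
For non-resonant $(\hbar,x)$, the $B_x$-module $n_q$ has the same dimension as $n$, and it is irreducible if $n$ is. Every $V\in\Cc$ is completely reducible over $B_x$, with the same multiplicities as the classical module $V$ over $G^\theta$.
\end{corollary}
\begin{proof}
By Lemma \ref{grad}, the spaces $N[\la]$ make sense for any $B_x$-submodule $N\subset V$, with $U_X$ in place of $\g_X$. The space $V[\la]$ has the classical dimension.

Choose $\la$ in its class as in (S2), for the classical module $V$. The evaluation map $\Hom_{B_x}(V_\la,V)\to V[\la]$ is injective by Lemma \ref{cyc}. It is bijective, since both sides have the classical dimensions by Theorem \ref{main}. As $v_\la^+$ generates $V_\la$, it restricts to a bijection
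\begin{equation}\label{ev}
\Hom_{B_x}(V_\la,N)\simeq N[\la]
\end{equation}
for every submodule $N\subset V$.

If $n$ is a summand of $V$, this gives $\dim n_q[\la]=\dim n[\la]$ for all classes, whence $\dim n_q=\dim n$. Suppose that $n$ is irreducible, and let $N\subset n_q$ be a non-zero submodule. Some $N[\la]$ is non-zero, so (\ref{ev}) provides a non-zero map $V_\la\to N\subset n_q$. A non-zero morphism to a simple object of the semisimple category $\Nc_x$ has a right inverse. Therefore $N=n_q$.
\end{proof}
\end{parag}

\begin{parag}{\bf Monodromy of the cyclotomic KZ equations.}
Let $V=V_\la$ with $\si\la=\la$; this is no restriction when $\theta$ is inner. Identify $V^\si$ with $V$ by $\si_\la$. In a $\si$-braided module category, the braid group of type $B_k$ then acts on $n\tp V^{\tp k}$. Its generators act by $e_{n,V}$ and by the braidings of adjacent copies of $V$.

\begin{corollary}
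Let $(\hbar,x)$ be non-resonant, and let $n$ be a finite dimensional $G^\theta$-module. The monodromy representation of (\ref{KZ}) on $n\tp V^{\tp k}$ is isomorphic to the representation on $n_q\tp V^{\tp k}$ generated by $\Ru^\si_{10}K^x_1\Ru_{01}$ and by $\mathrm{flip}\circ\Ru_{i,i+1}$, $1\le i<k$. For trivial $n$ the first generator is $K^x_1$.
\end{corollary}
\begin{proof}
The two spaces are $\oplus_\nu\,\nu\tp\Hom(\nu,n\tp V^{\tp k})$ and $\oplus_\nu\,\nu_q\tp\Hom(\nu_q,n_q\tp V^{\tp k})$, with the braid group acting on the second factors. These actions are isomorphic by Theorem \ref{main} and Lemma \ref{pin}. Finally, $\dim\nu=\dim\nu_q$ by Corollary \ref{red}.
\end{proof}
\end{parag}

\begin{parag}{\bf Unitarity.}
Let $\hbar\in i\R\setminus\{0\}$ and $x\in\R$. Suppose that $\theta$ preserves the compact form of $\g$, and that $B_x$ is stable under the compact $*$-structure of $U$. This is the setting of \cite{DNTY1}. Both $\M_x$ and $\Nc_x$ are then module C$^*$-categories.

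Choose $F$ unitary. Then $\eta$ is unitary too, because $\eta^*\eta$ is given by a positive character of the finite group $P/Q$. Similarly, $g$ is unitary because $g^*g$ is positive and central in $G$.

\begin{thm}
Under these assumptions the equivalence of Theorem \ref{main} is unitary.
\end{thm}
\begin{proof}
We claim that in both categories
\begin{equation}\label{adj}
e_V^*=a(\la)\,e_{V^\si}\quad\text{for }V=V_\la,\qquad |a(\la)|=1 .
\end{equation}
In $\M_x$, the S-matrix $e_V$ is the product of a unitary operator and the positive operator $q^{-D}$. The composite $e_{V^\si}e_V$ is a root of unity times $q^{-2D}$. This gives (\ref{adj}).

In $\Nc_x$, the adjoint of $K^x_V$ is $B_x$-linear. It obeys (\ref{tri}), since that condition is symmetric under taking adjoints. By (\ref{uniq}) it equals $a(\la)K^x_{V^\si}$ for a non-zero scalar $a(\la)$. Now take the adjoint of (\ref{fus}), using $c_{V,W}^*=c_{W,V}$ and the reflection equation. We obtain $a(\nu)=a(\la)a(\la')$ whenever $V_\nu\subset V_\la\tp V_{\la'}$. So $a$ is a character of $P/Q$, and (\ref{adj}) follows.

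The scalar $a(\la)$ in (\ref{adj}) is the only number of modulus one for which $a(\la)e_{V^\si}e_V$ has positive spectrum. The equivalence preserves $e_{V^\si}e_V$, so $a(\la)$ is the same in both categories. Hence the equivalence commutes with taking adjoints of the $e_V\tp1$ and of the morphisms of $\Cc$. These generate all morphisms $m\tp V\to m\tp W$, because the moment maps are onto. Thus the equivalence is a $*$-functor. It sends $m\tp V$ to $m'\tp V$, and its module structure is given by the associators, which are unitary.
\end{proof}
\end{parag}

\begin{parag}{\bf Concluding remark.}
We have not treated resonant parameters, in particular roots of unity, nor the $\kk$-modules that do not integrate to $G^\theta$. Proposition \ref{crit}, however, makes no reference to symmetric pairs. For any other semisimple braided module category, such as the third category of \cite{DNTY1}, it reduces the comparison with $\Nc_x$ to the computation of a central character and an upper bound on multiplicities.
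\end{parag}

\end{document}
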